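\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,stmaryrd}
\usepackage[text={15cm,22cm},centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\ceq}{c_{\rm eq}}
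\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Muskat problem with moving contact lines]{Large-data well-posedness and stability for the Muskat problem with moving contact lines}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study one or two fluids in a porous medium, under gravity and surface tension, when the interface meets the wall of the vessel along a contact line whose speed depends on the contact angle. For one fluid in a two-dimensional vessel with vertical walls, Bocchi, Castro and Gancedo obtained a priori estimates near equilibrium. We prove that, in every dimension and in every smooth bounded vessel, any connected initial interface of class $C^{1+\beta}$, $\beta>0$, transversal to the wall generates a unique classical solution. No smallness, compatibility condition or restriction on the contact angle is needed. The result is sharp in the H\"older scale: in three dimensions there are $C^1$ data, arbitrarily close to equilibrium, from which no solution emanates. We also show that an equilibrium is nonlinearly stable exactly when it is a local minimizer of the energy, provided that it is nondegenerate or that the wall is analytic near the contact line.
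\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper concerns the motion of an interface in a porous medium, or in a Hele-Shaw cell, when it touches the wall of the container.

Let $d\geq1$. The vessel is a bounded connected open set $\cV\subset\R^{d+1}$ with smooth boundary and outward unit normal $n$. An \emph{interface} is a compact connected embedded $C^1$ hypersurface $\Gamma\subset\overline{\cV}$, with nonempty boundary $\pa\Gamma=\Gamma\cap\pa\cV$, which is transversal to $\pa\cV$ and divides $\cV$ into two components, labelled $\Omega^-$ and $\Omega^+$. Menisci, drops and liquid bridges are examples. We write $N$ for the unit normal pointing out of $\Omega^-$ and $\kappa=\dv_\Gamma N$ for the mean curvature.

The fluids are incompressible and obey Darcy's law,
\begin{equation}\label{darcy}
\nabla\cdot u^\pm=0,\qquad u^\pm=-k^\pm\big(\nabla p^\pm+g\rho^\pm e_{d+1}\big)\qquad\text{in }\Omega^\pm(t).
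\end{equation}
Here $u^\pm$ and $p^\pm$ are the velocities and the pressures, $g$ is the gravitational constant, $\rho^\pm$ are the densities, and the constants $k^\pm>0$ are the ratios of permeability to viscosity. With surface tension $\sigma>0$, the conditions on the interface and on the wall are
\begin{equation}\label{bc}
p^--p^+=\sigma\kappa,\quad V=u^\pm\cdot N\quad\text{on }\Gamma(t),\qquad u^\pm\cdot n=0\quad\text{on }\pa\cV\cap\pa\Omega^\pm(t),
\end{equation}
where $V$ is the normal velocity of $\Gamma(t)$. This is the two-phase Muskat problem. In the one-phase problem $\Omega^+$ is dry: $p^+=\rho^+=0$ and the equations containing $u^+$ are dropped. We treat both problems together, and we allow $\fg=g(\rho^--\rho^-_0)$, with $\rho^-_0:=\rho^+$, that is
\[
\fg=g(\rho^--\rho^+),
\]
to have either sign.

\subsection{Contact lines}
The contact angle $\omega\in(0,\pi)$, measured through $\Omega^-$, is defined on $\pa\Gamma$ by $\cos\omega=-N\cdot n$. Let $V_{\rm cl}$ be the normal speed of $\pa\Gamma(t)$ within the wall, positive when $\Omega^-$ advances. As in \cite{RenE,GT18,BCG}, we impose
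\begin{equation}\label{law}
V_{\rm cl}=F(\ceq-\cos\omega)\quad\text{on }\pa\Gamma(t),\qquad \ceq=\llbracket\gamma\rrbracket/\sigma .
\end{equation}
The constant $\llbracket\gamma\rrbracket\in\R$ is the difference of the two wall tensions, and $F\in C^\infty(\R)$ satisfies $F(0)=0$ and $F'>0$. The model of \cite{BCG} is the one-phase problem with $d=1$, vertical walls and $F(s)=\sigma s$.

The flow preserves $|\Omega^-|$ and dissipates the energy
\begin{equation}\label{energy}
E=\sigma|\Gamma|-\llbracket\gamma\rrbracket\,|\pa\Omega^-\cap\pa\cV|+\fg\int_{\Omega^-}z_{d+1}\,dz .
\end{equation}
An \emph{equilibrium} is a smooth interface on which $\sigma\kappa+\fg z_{d+1}$ is constant and which satisfies Young's law $\cos\omega=\ceq$.

\subsection{Main results}
Interfaces close to a given one are described, in a \emph{chart}, by a height function $h$ on a smooth reference interface $\Sigma$, in such a way that $|\Omega^-|$ equals a constant plus $\int_\Sigma h$. See Section \ref{sec-chart}. Convergence of interfaces means convergence of height functions, and $C^{1+}$ stands for $C^{1+\beta}$ with some $\beta>0$.

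A \emph{classical solution} on $(0,T)$ is a family of interfaces given, locally in time, by a height function of class $C^2$ in $(t,x)$ up to the contact line, together with harmonic pressures $p^\pm(t)\in C^1(\overline{\Omega^\pm(t)})$, such that \eqref{darcy}--\eqref{law} hold pointwise. It has \emph{datum} $\Gamma_0$ if $\Gamma(t)\to\Gamma_0$ in $C^{1+}$ as $t\downarrow0$.

\begin{theorem}\label{thm-wp}
Let $\Gamma_0$ be any interface of class $C^{1+\beta}$, $0<\beta<1$.
\begin{enumerate}
\item[(i)] There is a unique maximal classical solution with datum $\Gamma_0$, defined on an interval $(0,T_{\max})$.
\item[(ii)] There are $T>0$, $\alpha\in(0,\beta)$ and a $C^{1+\beta}$ neighborhood of $\Gamma_0$ on which $T_{\max}>T$ and the map $h_0\mapsto h\in C([0,T];C^{1+\alpha}(\Sigma))$ is smooth.
\item[(iii)] If $T_{\max}<\infty$, no sequence $\Gamma(t_j)$ with $t_j\uparrow T_{\max}$ converges in $C^{1+}$ to an interface.
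\end{enumerate}
\end{theorem}

The datum need not be a graph, its curvature may be unbounded, and its contact angle may vary through $(0,\pi)$ along the contact line. The exponent $\alpha$ is limited only by $\beta$ and by the angles, see \eqref{alpha}.

For the long-time behavior, let $\Gamma_s$ be an equilibrium, take $\Sigma=\Gamma_s$ and fix $\beta\in(0,1)$. We consider perturbations with $\int_\Sigma h=0$. We call $\Gamma_s$ a \emph{local minimizer} if $E(h)\geq E(0)$ for all such $h$ that are small in $C^{1+\beta}$. We call it \emph{stable} if, for each $\eps>0$, all such data that are small enough in $C^{1+\beta}$ give global solutions with $\sup_t\|h(t)\|_{C^1}\leq\eps$. It is \emph{nondegenerate} if the second variation $E''(0)$, as a form on functions of zero mean, has trivial kernel. Our hypothesis is
\begin{equation}\label{H}\tag{H}
\Gamma_s\text{ is nondegenerate, or }\pa\cV\text{ is real analytic near }\pa\Gamma_s .
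\end{equation}
The second alternative covers drops on a flat floor, which are degenerate because of translations.

\begin{theorem}\label{thm-stab}
\begin{enumerate}
\item[(i)] An equilibrium $\Gamma_s$ satisfying \eqref{H} is stable if and only if it is a local minimizer.
\item[(ii)] In that case, solutions with the same volume starting $C^{1+\beta}$-close to $\Gamma_s$ converge in $C^2$ to an equilibrium of the same energy. If $\Gamma_s$ is nondegenerate, they converge to $\Gamma_s$ exponentially fast.
\item[(iii)] If a global solution of any size has a $C^{1+}$ accumulation point $\Gamma_\infty$ as $t\to\infty$, then $\Gamma_\infty$ is an equilibrium. If $\Gamma_\infty$ satisfies \eqref{H}, then $\Gamma(t)\to\Gamma_\infty$ in $C^2$.
\end{enumerate}
\end{theorem}

We say that the vessel has \emph{vertical walls} if $\cV\cap\{a_1\leq z_{d+1}\leq a_2\}=D\times[a_1,a_2]$ for a domain $D\subset\R^d$. A function $\overline D\to(a_1,a_2)$ of class $C^1$ then defines an interface, with $\Omega^-$ below its graph.

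\begin{corollary}\label{cor}
Let the walls be vertical, let $\fg\geq0$, and let the graph of $h_s$ be an equilibrium. Every $h_0$ with the mean of $h_s$ and with $\|h_0-h_s\|_{C^{1+\beta}(\overline D)}$ small generates a unique global classical solution, which converges to $h_s$ exponentially fast in $C^2(\overline D)$.
\end{corollary}

For one phase and $d=1$, this gives the global well-posedness and stability left open in \cite{BCG}. Our last result shows that, in three dimensions, neither Theorem \ref{thm-wp} nor Corollary \ref{cor} holds with $\beta=0$.

\begin{theorem}\label{thm-ill}
Let $d=2$, let the walls be vertical and let $h_s:\overline D\to(a_1,a_2)$ be smooth. There are functions $h_0\in C^1(\overline D)$, arbitrarily close to $h_s$ in $C^1$, such that no classical solution, on any interval $(0,T)$, converges to the graph of $h_0$ in $C^1$ as $t\downarrow0$. There is not even one made of uniformly Lipschitz graphs with $h(t)\to h_0$ in $H^1(D)$.
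\end{theorem}

\subsection{Previous results and main novelties}
Without contact lines, the Muskat problem with surface tension is a parabolic equation of third order. Classical solutions and the stability of equilibria are treated in \cite{ES,PS}. Nguyen \cite{Ng} proved local well-posedness for graphs in $H^s(\R^d)$, $s>1+d/2$, spaces which embed into $C^{1+}$. Chen, Hu and Nguyen \cite{CHN} reached arbitrary $C^1$ graphs for $d=1$ and equal viscosities. Theorem \ref{thm-ill} is in contrast with that result.

For Darcy flow with contact points, Bazaliy and Friedman \cite{BF} constructed solutions whose contact points do not move. Kn\"upfer and Masmoudi \cite{KM} treated thin spreading drops with a small fixed angle. The closest work to ours is that of Bocchi, Castro and Gancedo \cite{BCG}. They consider the law \eqref{law} with any equilibrium angle, and prove global a priori bounds and exponential decay for smooth solutions near equilibrium. All these works concern one fluid in two dimensions. We know of no existence result in the literature for \eqref{darcy}--\eqref{law} with large data, with two phases, or with $d\geq2$.

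For the Stokes and Navier--Stokes equations with the law \eqref{law}, the two-dimensional theory near equilibrium was developed in \cite{GT18,ZT,GT24,Ya}; see \cite{GKLMS} for a small fixed angle. In three dimensions, Guo, Tice and Yang \cite{GTY} recently obtained a priori estimates near equilibrium, leaving the construction of solutions for later. For the related Mullins--Sekerka flow, strong solutions and stability are studied in \cite{ARW,GR} when the angle is $\pi/2$. Quasi-static drop models, which keep the contact law but omit the fluid, are analyzed in \cite{EG,FK}.

From \cite{BCG} we take the idea of regarding the potential as the solution of a Neumann problem. The rest of our method is different, and it rests on two observations.

The first is that there are two time scales. A disturbance of length $\ell$ relaxes in time $\ell^3$ on the interface, but only in time $\ell$ on the contact line. At high frequencies the linearized problem is therefore triangular. It consists of a Muskat problem with \emph{pinned} contact line and of a first-order equation on the contact line, of the kind found in quasi-static models. The same gap is behind Theorem \ref{thm-ill}: on intermediate scales the interface must become a minimal surface before its boundary has had time to move.

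The second observation handles the pinned problem. At lengths much larger than $|\lambda|^{-1/3}$, its resolvent equation reduces to a mixed problem (one phase) or a transmission problem (two phases) in a wedge. For every angle in $(0,\pi)$ and every viscosity ratio, the positive singular exponents of these problems are \emph{strictly larger than $1/2$}. This is exactly what is needed to convert the energy identity into a $C^{1+\alpha}$ estimate, with no weights and no explicit symbol. The conversion is done by a blow-up argument in the spirit of \cite{AL,Si97}.

We also use Amann's multiplier theorem \cite{Am}, Angenent's parameter trick \cite{An} and Simon's form of the \L ojasiewicz inequality \cite{Si83}.

\subsection{General notation}
The norm of $C^r$, for noninteger $r>0$, is $\|\cdot\|_r$. On $\Sigma$, the symbols $\nabla$ and $\dv$ are the intrinsic ones, and $\nu$ is the outward conormal of $\pa\Sigma$. For $0<\alpha<1$, $C^{\alpha-1}(\Sigma)$ is the space of distributions $\dv G$ in the interior of $\Sigma$, with $G\in C^\alpha$ and the quotient norm. Solving a Dirichlet problem shows that $L^\infty(\Sigma)\subset C^{\alpha-1}(\Sigma)$. Primes on nonlinear maps denote Fr\'echet derivatives. In Sections \ref{sec-ell} and \ref{sec-res} functions may be complex valued, and products are bilinear. We use freely the classical Schauder estimates on smooth domains, including the $C^{1+\alpha}$ estimates for equations in divergence form \cite{GiTr,Gi}.

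\subsection{Outline of the paper}
Section \ref{sec-form} transfers the problem to a fixed domain, and Section \ref{sec-energy} deals with the energy. Section \ref{sec-ell} contains the elliptic estimates. The resolvent estimate, which is the core of the paper, is proved in Section \ref{sec-res} and used in Section \ref{sec-constr} to construct solutions. The main results are proved in Section \ref{sec-main}. Appendix \ref{app} collects some tools.

\section{Potential and fixed-boundary formulations}\label{sec-form}

\subsection{Potential formulation}
Let $\phi^\pm=-p^\pm-g\rho^\pm z_{d+1}$, so that $u^\pm=k^\pm\nabla\phi^\pm$. Write $[\phi]=\phi^--\phi^+$ for the jump across the interface. In the one-phase case functions are set equal to zero in $\Omega^+$, so the jump is the trace. Then \eqref{darcy}--\eqref{bc} consist of the Neumann problem
\begin{equation}\label{neu}
\Delta\phi^\pm=0\ \text{ in }\Omega^\pm(t),\qquad k^\pm\nabla\phi^\pm\cdot N=V\ \text{ on }\Gamma(t),\qquad\nabla\phi^\pm\cdot n=0\ \text{ on the wall},
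\end{equation}
and of the condition
\begin{equation}\label{LY}
\sigma\kappa+\fg z_{d+1}+[\phi]=0\quad\text{on }\Gamma(t).
\end{equation}

\subsection{Fixed-boundary formulation}\label{sec-chart}
A \emph{chart} consists of a smooth interface $\Sigma$ and a smooth diffeomorphism $X$ of $\Sigma\times[-\delta,\delta]$ onto a neighborhood of $\Sigma$ in $\overline\cV$, with the following properties: $X(x,0)=x$; the wall corresponds to $\pa\Sigma\times[-\delta,\delta]$; the side $\Omega^-$ corresponds to $y<0$; and Lebesgue measure corresponds to $dx\,dy$, where $dx$ is the surface measure of $\Sigma$. Each function in
\[
\cU=\{h\in C^1(\Sigma):\|h\|_{L^\infty}<\delta/4\}
\]
defines an interface $\Gamma_h=\{X(x,h(x)):x\in\Sigma\}$.

\begin{lemma}\label{lem-chart}
Every interface $\Gamma_0$ is of the form $\Gamma_{h_0}$ in some chart. If $\Gamma_0$ is smooth, one can take $\Sigma=\Gamma_0$. If in addition $\pa\cV$ is analytic near $\pa\Gamma_0$, one can arrange that $X$ extends smoothly to small complex $y$, holomorphically in $y$.
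\end{lemma}

\begin{proof}
By transversality and a partition of unity, there is a smooth vector field $Z$, tangent to the wall, with $Z\cdot N>0$ on $\Gamma_0$. For some $s_0>0$, its flow identifies $\Gamma_0\times[-2s_0,2s_0]$ with a neighborhood of $\Gamma_0$ in $\overline\cV$, on which the flow time is a $C^1$ function. Approximate this function in $C^1$ by a smooth one. The zero set $\Sigma$ of the latter is a smooth interface, as close to $\Gamma_0$ as we wish, which meets each flow line once. The flow from $\Sigma$ is a diffeomorphism on $\Sigma\times[-s_0,s_0]$, and its Jacobian $J(x,s)$ lies between two positive constants independent of the approximation. Replacing $s$ by $y=\int_0^sJ(x,s')\,ds'$ gives the chart. If $\Gamma_0$ is smooth, no approximation is needed.

In the analytic case, let $\pi_w$ be the nearest point projection onto the wall. For $x\in\Sigma$ near $\pa\Sigma$ put
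\[
\zeta(x,s)=\pi_w(x+sZ(x)),\qquad X_1(x,s)=\zeta(x,s)-\dist(x,\pa\cV)\,n(\zeta(x,s)).
\]
This map is analytic in $s$ and preserves the distance to the wall. Moreover $X_1(x,0)=x$, and $\pa_sX_1(x,0)=Z(x)$ on $\pa\Sigma$. In place of the flow we use $\chi X_1+(1-\chi)(x+sZ(x))$ for small $s$, where $\chi(x)$ equals $1$ near $\pa\Sigma$ and is supported in a thin collar. The passage from $s$ to $y$ preserves holomorphy.
\end{proof}

A change of chart preserves $C^1$ convergence and $C^{1+\beta}$ bounds. By interpolation, it preserves $C^{1+}$ convergence.

Fix a chart. From now on $\Omega^\pm$ are the two sides of $\Sigma$. We set $\Omega=\Omega^-$ in the one-phase case and $\Omega=\Omega^-\cup\Omega^+$ in the two-phase case, so functions in $H^1(\Omega)$ may jump across $\Sigma$. Fix $\xi\in C_c^\infty(-1,1)$ with $\xi(0)=1$ and $|\xi'|\leq2$. For $r\leq\delta$, a function $\psi$ on $\Sigma$ has the lift
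\begin{equation}\label{lift}
\mathsf E_r\psi=\psi(x)\,\xi(y/r)\,\mathbf 1_{\Omega^-},\qquad[\mathsf E_r\psi]=\psi .
\end{equation}

For $h\in\cU$, let $\varphi_h$ be the $C^1$ diffeomorphism of $\overline\cV$ given in the chart by
\[
(x,y)\mapsto\big(x,\,y+\xi(y/\delta)h(x)\big)
\]
and equal to the identity elsewhere. It maps $\Sigma$ onto $\Gamma_h$. We put $\Phi=\phi\circ\varphi_h$ and
\[
K_h=k^\pm\det(\nabla\varphi_h)\,(\nabla\varphi_h)^{-1}(\nabla\varphi_h)^{-T}\quad\text{in }\Omega^\pm .
\]
In the two-phase case we remove the free additive constant by requiring $\int_{\Omega^+}\Phi=0$.

Let $|\cdot|$ be the Euclidean norm of a covector at $X(x,y)$. The covector $dy-dh$ is conormal to $\Gamma_h$. Hence the area element is $dS=|dy-dh|\,dx$, and $V\,dS=\pa_th\,dx$. It follows that $\sigma\kappa+\fg z_{d+1}$ equals
\[
\cA(h)=-\dv\pa_pL(x,h,\nabla h)+\pa_yL(x,h,\nabla h),
\]
where $L(x,y,p)=\sigma|dy-p|+\fg\int_0^yX_{d+1}(x,y')\,dy'$. Similarly $V_{\rm cl}=\pa_th/|dy-dh|_w$, where $|\cdot|_w$ is the norm of the restriction to the wall. So \eqref{law} reads $\pa_th=\cB(h)$, with
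\[
\cB(h)=W(x,h,\nabla h),\qquad W(x,y,p)=|dy-p|_w\,F\Big(\ceq+\frac{(dy-p)\cdot n}{|dy-p|}\Big).
\]
The functions $L$ and $W$ are smooth, and for all $(x,y,p)$
\begin{equation}\label{struct}
\pa_p^2L>0,\qquad-\pa_pW\cdot\nu>0 .
\end{equation}
The first inequality is the strict convexity of a Euclidean norm on an affine hyperplane that misses the origin. For the second, note that the covector $\nu$ is a positive multiple of $n$. Adding a positive multiple of $\nu$ to $p$ therefore leaves $|dy-p|_w$ unchanged and decreases the argument of $F$, at the rate $|\nu|\sin^2\omega/|dy-p|$.

Let $\cK_h\Phi$ be the functional $\zeta\mapsto\int_\Omega K_h\nabla\Phi\cdot\nabla\zeta$ on $H^1(\Omega)$, and identify a function $q$ on $\Sigma$ with the functional $\zeta\mapsto\int_\Sigma q[\zeta]$. For $h\in C^2$ and $\Phi(t)\in C^1(\overline{\Omega^\pm})$, the system \eqref{darcy}--\eqref{law} is equivalent to
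\begin{equation}\label{sys}
\pa_th=\cK_h\Phi,\qquad\cA(h)+[\Phi]=0\ \text{ on }\Sigma,\qquad\pa_th=\cB(h)\ \text{ on }\pa\Sigma .
\end{equation}

\section{Energy and dissipation}\label{sec-energy}

Let $J_w(x,y)>0$ be the area density of the wall in the chart. Up to a constant,
\[
E(h)=\int_\Sigma L(x,h,\nabla h)-\llbracket\gamma\rrbracket\int_{\pa\Sigma}\int_0^hJ_w\,dy .
\]
The dissipation is
\[
\cD=\int_\Omega K_h\nabla\Phi\cdot\nabla\Phi+\sigma\int_{\pa\Gamma}(\ceq-\cos\omega)F(\ceq-\cos\omega)\geq0 .
\]
Let $\mathring H^1$ be the space of functions in $H^1(\Sigma)$ with zero mean, and let $\|\cdot\|_*$ be the norm of its dual.

\begin{proposition}\label{prop-energy}
Along a classical solution, $\int_\Sigma h$ is constant and $\frac{d}{dt}E=-\cD$. Moreover,
\begin{equation}\label{grad}
\|\pa_th\|_*+\|E'(h)\|_*\leq C\sqrt{\cD},
\end{equation}
where $C$ depends only on the chart and on a bound for $\|h\|_{C^1}$.
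\end{proposition}

\begin{proof}
Testing the first equation in \eqref{sys} with $\mathbf 1_{\Omega^-}$ gives the conservation of volume. Testing it with $\mathsf E_\delta\psi$ gives the bound for $\pa_th$. By the first variation formula for the area and the second equation,
\[
E'(h)\psi=-\int_\Sigma[\Phi]\psi-\sigma\int_{\pa\Sigma}(\ceq-\cos\omega)J_w\psi .
\]
For $\psi=\pa_th$ this equals $-\cD$, since $\int_\Sigma[\Phi]\pa_th=\int_\Omega K_h\nabla\Phi\cdot\nabla\Phi$ and $J_w\pa_th$ is the pull-back of $V_{\rm cl}$ times the area element of $\pa\Gamma$. If $\psi$ has zero mean, we may subtract from $\Phi$ its mean on each side. The bound for $E'(h)$ then follows from the trace and Poincar\'e inequalities, because $sF(s)\geq cs^2$ on bounded sets.
\end{proof}

The next proof is the reduction of Simon \cite{Si83}. In the analytic case we use the holomorphic chart of Lemma \ref{lem-chart}.

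\begin{proposition}\label{prop-loj}
Let $\Sigma=\Gamma_s$ be an equilibrium satisfying \eqref{H}. There is $\theta\in(0,1/2]$ such that
\begin{equation}\label{loj}
|E(h)-E(0)|^{1-\theta}\leq C\|E'(h)\|_*
\end{equation}
for all $h$ of zero mean that are small in $C^1$. If $\Gamma_s$ is nondegenerate, then $\theta=1/2$ and $\|h\|_{H^1}\leq C\|E'(h)\|_*$.
\end{proposition}

\begin{proof}
We have $E'(0)=0$ on $\mathring H^1$. The symmetric form $E''(0)$ on $\mathring H^1$ satisfies G\aa rding's inequality, so its kernel $\mathcal Z$ has finite dimension. It consists of smooth functions. If $\Pi$ is the $L^2$ projection onto $\mathcal Z$, then $E''(0)+\Pi$ is an isomorphism of $\mathring H^1$ onto its dual. Put $\mathcal M(h)=E'(h)+\Pi h$. The form $E''(h)-E''(0)$ has norm $O(\|h\|_{C^1})$ on $H^1$, so
\begin{equation}\label{loj1}
\|h-\tilde h\|_{H^1}\leq C\|\mathcal M(h)-\mathcal M(\tilde h)\|_*
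\end{equation}
for $h,\tilde h$ of zero mean and small in $C^1$. If $\mathcal Z=\{0\}$, we take $\tilde h=0$ and use $|E(h)-E(0)|\leq C\|h\|_{H^1}^2$.

In the analytic case, let $Y$ be the space of functionals $\psi\mapsto\int_\Sigma(G\cdot\nabla\psi+f\psi)+\int_{\pa\Sigma}f_1\psi$ on $\mathring H^1$, with $G,f,f_1\in C^{1/2}$. The maps $E$ and $\mathcal M:\mathring H^1\cap C^{3/2}\to Y$ are analytic near $0$. By Schauder theory for the conormal problem, $\mathcal M'(0)$ is an isomorphism between these spaces. So $\mathcal M$ has an analytic local inverse, and $E\circ\mathcal M^{-1}$ is analytic near $0\in\mathcal Z$. The \L ojasiewicz gradient inequality \cite{Lo} for this function gives \eqref{loj} for $\tilde h=\mathcal M^{-1}(\Pi h)$. Since $\mathcal M(h)-\mathcal M(\tilde h)=E'(h)$, \eqref{loj1} yields $\|h-\tilde h\|_{H^1}\leq C\|E'(h)\|_*$. Hence $\|E'(\tilde h)\|_*\leq C\|E'(h)\|_*$ and $|E(h)-E(\tilde h)|\leq C\|E'(h)\|_*^2$, and \eqref{loj} follows for $h$.
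\end{proof}

\section{Elliptic estimates}\label{sec-ell}

For $x\in\Sigma$ let $\Sigma_r(x)=\Sigma\cap B_r(x)$ and $\Omega_r(x)=\Omega\cap B_r(x)$. Local arguments are carried out in measure-preserving coordinates in which $\Sigma$ is a piece of $\R^d$ or of $\{x_d\geq0\}$, and $\Omega^\pm=\{\pm y>0\}$. Euclidean and coordinate balls are comparable, so passing from one to the other only changes constants.

Given $h\in\cU$, we define
\begin{equation}\label{astar}
\omega_*=\max_{\pa\Gamma_h}\max(\omega,\pi-\omega)\in[\tfrac\pi2,\pi),\qquad\alpha_*=\alpha_*(h)=\frac{\pi}{2\omega_*}-\frac12\in(0,\tfrac12].
\end{equation}

\subsection{Model problems in a wedge}
Let $\cC^\pm\subset\R^{d+1}$ be either two complementary half-spaces or, in cylindrical coordinates $(\varrho,\vartheta,z')$, the wedges
\[
\cC^-=\{0<\vartheta<\omega\},\qquad\cC^+=\{\omega<\vartheta<\pi\},\qquad\pi-\omega_*\leq\omega\leq\omega_* .
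\]
The \emph{edge} is the separating hyperplane in the first case and $\{\varrho=0\}$ in the second. Let $\cC$ be $\cC^-$ or $\cC^-\cup\cC^+$, according to the number of phases, and let $k=k^\pm$ in $\cC^\pm$. We consider two problems in $B_R=B_R(0)$, with $H^1$ test functions $\zeta$ vanishing near $\pa B_R$:
\begin{itemize}
\item[(N)] $\Psi\in H^1(\cC^\pm\cap B_R)$, for one choice of sign, and $\int\nabla\Psi\cdot\nabla\zeta=0$ for all $\zeta$;
\item[(T)] $\Psi\in H^1(\cC\cap B_R)$, $[\Psi]=0$, and $\int k\nabla\Psi\cdot\nabla\zeta=0$ for all $\zeta$ with $[\zeta]=0$.
\end{itemize}
If we freeze $K_h$ at a point of $\Sigma$, the corresponding problems in local coordinates are carried to (N) and (T) by a linear map, the differential of $\varphi_h\circ X$ at that point. The opening $\omega$ is then the contact angle of $\Gamma_h$.

\begin{lemma}\label{lem-model}
Let $0<r\leq R$. Solutions of {\rm(T)} satisfy
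\begin{equation}\label{decayT}
\int_{B_r}k|\nabla\Psi|^2\leq\Big(\frac rR\Big)^{d+2\alpha_*}\int_{B_R}k|\nabla\Psi|^2 .
\end{equation}
For each solution $\Psi$ of {\rm(N)} there is a linear solution $\Psi_1$ such that
\begin{equation}\label{decayN}
\int_{B_r}|\nabla\Psi|^2\leq\Big(\frac rR\Big)^{d+1}\!\int_{B_R}|\nabla\Psi|^2,\qquad\int_{B_r}|\nabla(\Psi-\Psi_1)|^2\leq\Big(\frac rR\Big)^{d+1+4\alpha_*}\!\int_{B_R}|\nabla\Psi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the form $\int k|\nabla Y|^2$ on the relevant part of the unit sphere, with the constraint $[Y]=0$ in case (T). It has a basis of eigenfunctions $Y_j$, orthonormal in $L^2(k)$, with eigenvalues $m_j(m_j+d-1)$, $m_j\geq0$. Each $|z|^{m_j}Y_j$ is a solution. The coefficients of a solution $\Psi$ in this basis solve Euler equations in $|z|$, whose singular solutions have infinite energy. Hence
\[
\Psi=\sum c_j|z|^{m_j}Y_j,\qquad\int_{B_r}k|\nabla\Psi|^2=\sum m_j|c_j|^2r^{d-1+2m_j}.
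\]
In particular, homogeneous solutions of negative degree vanish, and those of degree zero are constant. It remains to locate the positive degrees $m$.

By difference quotients, derivatives of a solution along the edge are solutions. So a homogeneous solution of degree $m\in(0,1)$ is invariant along the edge. In the half-space case an invariant solution is affine on each side, and it is constant for (N). In the wedge case, an invariant solution of degree $m>0$ equals $A^-\varrho^m\cos m\vartheta$ in $\cC^-$ and $A^+\varrho^m\cos m(\pi-\vartheta)$ in $\cC^+$.

For (T) with one phase we need $A^-\cos m\omega=0$. With two phases we need
\[
A^-\cos m\omega=A^+\cos m(\pi-\omega),\qquad k^-A^-\sin m\omega=-k^+A^+\sin m(\pi-\omega).
\]
If $0<m<\pi/(2\omega_*)$, all four trigonometric factors are positive, and so $A^\pm=0$. Every positive degree is therefore at least $\frac12+\alpha_*$, which proves \eqref{decayT}.

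For (N) we need $\sin m\omega=0$ or $\sin m(\pi-\omega)=0$. So there is no nonzero invariant solution with $0<m<\pi/\omega_*=1+2\alpha_*$, and in particular there is no degree in $(0,1)$. If $1\leq m<1+2\alpha_*\leq2$, the derivatives along the edge have degree in $[0,1)$. They are thus constant, and zero unless $m=1$. After subtracting a linear function of the edge variables we obtain an invariant solution of degree $m$, which vanishes. This proves \eqref{decayN}.
\end{proof}

\subsection{Neumann problem in $\Omega$}
For $0<\alpha<1/2$, let $M$ be the Morrey space of vector fields on $\Omega$ with
\[
\|H\|_M^2=\sup_{x\in\Sigma,\ r>0}r^{-d-2\alpha}\int_{\Omega_r(x)}|H|^2<\infty .
\]
The trace and Poincar\'e inequalities give $\inf_c\int_{\Sigma_r(x)}|[\Phi]-c|^2\leq Cr^{d+1+2\alpha}\|\nabla\Phi\|_M^2$. By Campanato's criterion,
\begin{equation}\label{trace}
\big|[\Phi](x)-[\Phi](x')\big|\leq C|x-x'|^{\frac12+\alpha}\|\nabla\Phi\|_M .
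\end{equation}
Let $P$ be the space of $\Phi\in H^1(\Omega)$ with $\nabla\Phi\in M$, and with $\int_{\Omega^+}\Phi=0$ if there are two phases. Its norm is
\[
\|\Phi\|_P=\|\nabla\Phi\|_M+\|[\Phi]\|_{L^\infty(\Sigma)}.
\]
Let $P^\sharp$ be the space of functionals
\begin{equation}\label{Psharp}
\zeta\mapsto\int_\Omega H\cdot\nabla\zeta+\int_\Sigma q[\zeta],\qquad H\in M,\quad q\in L^\infty(\Sigma),
\end{equation}
with the quotient norm, and let $P_0^\sharp$ be the hyperplane of those vanishing on $\mathbf 1_{\Omega^-}$. We fix $\psi_0\in C_c^\infty(\Sigma\setminus\pa\Sigma)$ with $\int_\Sigma\psi_0=1$.

\begin{proposition}\label{prop-neu}
Let $h\in\cU$ and $\Phi\in H^1(\Omega)$, and let $\cK_h\Phi$ be given by \eqref{Psharp}.
\begin{enumerate}
\item[(i)] There are $R_0,C>0$, depending on $h$ and $\alpha$, such that for $x\in\Sigma$ and $r\leq R\leq R_0$,
\[
\frac1{r^{d+2\alpha}}\int_{\Omega_r(x)}|\nabla\Phi|^2\leq C\Big(\frac1{R^{d+2\alpha}}\int_{\Omega_R(x)}|\nabla\Phi|^2+\|H\|_M^2+R^{1-2\alpha}\|q\|_{L^\infty}^2\Big).
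\]
\item[(ii)] The map $\Phi\mapsto(\cK_h\Phi,\int_\Sigma[\Phi]\psi_0)$ is an isomorphism $P\to P_0^\sharp\times\mathbb C$ which depends smoothly on $h\in\cU$. In particular $\cK_h:P\to P^\sharp$ is Fredholm of index zero.
\item[(iii)] If $h\in C^{1+\alpha}$, $q\in C^\alpha$ and $H=0$, then $\Phi\in C^1(\overline{\Omega^\pm})$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) We work on one side of $\Sigma$. Let $Q_R$ be the part on that side of a coordinate ball centered at $x$, and suppose first that $x\in\pa\Sigma$ or that the ball misses the wall. Let $\Psi$ solve the homogeneous Neumann problem in $Q_R$ with the coefficient frozen at $x$, and with $\Psi=\Phi$ on the spherical part of $\pa Q_R$. Testing with $\Phi-\Psi$ and using the trace inequality, we get
\[
\int_{Q_R}|\nabla(\Phi-\Psi)|^2\leq C\Big(o(1)\int_{Q_R}|\nabla\Phi|^2+R^{d+2\alpha}\|H\|_M^2+R^{d+1}\|q\|_{L^\infty}^2\Big).
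\]
Here $o(1)\to0$ as $R\to0$, uniformly in $x$, because $K_h$ is uniformly continuous on each side. By \eqref{decayN}, the function $I(r)=\int_{Q_r}|\nabla\Phi|^2$ satisfies
\[
I(r)\leq C\big((r/R)^{d+1}+o(1)\big)I(R)+CR^{d+2\alpha}\big(\|H\|_M^2+R^{1-2\alpha}\|q\|_{L^\infty}^2\big),
\]
and Lemma \ref{lem-iter} gives the estimate. For general $x$, we use the interior case for radii below $\dist(x,\pa\Sigma)$ and the boundary case, at the nearest point of $\pa\Sigma$, for larger radii.

(ii) Elements of $P_0^\sharp$ vanish on all locally constant functions. The Lax--Milgram theorem therefore solves the Neumann problem on each side, and the solution lies in $P$ by (i) and \eqref{trace}. It is unique up to a multiple of $\mathbf 1_{\Omega^-}$, which $\int_\Sigma[\Phi]\psi_0$ determines. Finally, $h\mapsto K_h\in L^\infty$ is smooth.

(iii) We may decrease $\alpha$ so that $\alpha<\alpha_*$. Away from $\pa\Sigma$ the claim is classical. Part (i), with $(1-\alpha)/2$ in place of $\alpha$, gives $I(R)\leq CR^{d+1-\alpha}$. For $x\in\pa\Sigma$ let $\Phi_x$ be the linear function with $K_h(x)\nabla\Phi_x=q(x)e_y$. It solves the frozen problem with constant flux $q(x)$. We compare $\Phi-\Phi_x$ with a frozen homogeneous solution as in (i). The error has energy at most
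\[
CR^{2\alpha}I(R)+CR^{d+1+2\alpha}\leq CR^{d+1+\alpha}.
\]
Let $I_1(r)$ be the minimum of $\int_{Q_r}|\nabla(\Phi-\Phi_x-\Psi_1)|^2$ over the linear solutions $\Psi_1$ of the frozen homogeneous problem. By \eqref{decayN},
\[
I_1(r)\leq C(r/R)^{d+1+4\alpha_*}I_1(R)+CR^{d+1+\alpha},
\]
so $I_1(r)\leq Cr^{d+1+\alpha}$. Summing over dyadic radii, we find vectors $p_x$, H\"older continuous in $x\in\pa\Sigma$, such that $\int_{Q_r}|\nabla\Phi-p_x|^2\leq Cr^{d+1+\alpha}$ and $p_x\cdot z$ solves the frozen problem with flux $q(x)$. Consider a point at distance $r$ from $\pa\Sigma$, with nearest point $x$. The Schauder estimate for $\Phi-p_x\cdot z$ on a ball of radius $cr$ gives $|\nabla\Phi-p_x|\leq Cr^{\alpha/2}$ there. Hence $\nabla\Phi$ is continuous up to $\pa\Sigma$.
\end{proof}

\subsection{Oblique derivative problem on $\Sigma$}

\begin{proposition}\label{prop-obl}
Let $a\in C^\alpha(\Sigma)$ be real, symmetric and positive definite, and let $b\in C^\alpha(\pa\Sigma)$ be a real vector field with $b\cdot\nu>0$. There are $\vartheta_0\in(0,\pi/4)$ and $C$ such that, if $\lambda=0$ or $|\arg\lambda|\leq\frac\pi2+\vartheta_0$, every $w\in C^{1+\alpha}(\Sigma)$ satisfies
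\begin{equation}\label{obl}
\|w\|_{1+\alpha}\leq C\big(\|\dv(a\nabla w)\|_{\alpha-1}+\|\lambda w+b\cdot\nabla w\|_{C^\alpha(\pa\Sigma)}+\|w\|_{L^\infty}\big).
\end{equation}
The constants depend on $a,b$ only through their norms and the lower bounds for $a$ and $b\cdot\nu$. The map $w\mapsto(-\dv(a\nabla w),b\cdot\nabla w)$ from $C^{1+\alpha}(\Sigma)$ to $C^{\alpha-1}(\Sigma)\times C^\alpha(\pa\Sigma)$ is Fredholm of index zero.
\end{proposition}

\begin{proof}
For $d=1$, \eqref{obl} follows from the Dirichlet estimate. For $d\geq2$, consider first constant coefficients and a compactly supported $w$ in a half-space. After a linear change of variables $a=\mathbb I$. Write $w=w_1+w_2$, where $w_2$ is the Poisson extension of the trace $w_0$ of $w$. The function $w_1$ vanishes on the boundary, so the Dirichlet estimate bounds $\|w_1\|_{1+\alpha}$ by the right-hand side of \eqref{obl}. The trace solves
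\[
\mathfrak p(D)w_0=(\lambda w+b\cdot\nabla w)-b\cdot\nabla w_1,\qquad\mathfrak p(\zeta)=\lambda+(b\cdot\nu)|\zeta|+ib_{\rm tan}\cdot\zeta .
\]
For small $\vartheta_0$, the values of $\mathfrak p-\lambda$ lie in the sector $|\arg|\leq\frac\pi2-2\vartheta_0$. Hence $|\mathfrak p|\geq c(|\lambda|+|\zeta|)$, and $|\nabla^j(1/\mathfrak p)|\leq C_j|\zeta|^{-1-j}$ uniformly in $\lambda$. The Littlewood--Paley pieces therefore satisfy $\|\Delta_jw_0\|_{L^\infty}\leq C2^{-j}\|\Delta_j\mathfrak p(D)w_0\|_{L^\infty}$ for $j\geq0$, and so
\[
\|w_0\|_{1+\alpha}\leq C\big(\|\mathfrak p(D)w_0\|_\alpha+\|w_0\|_{L^\infty}\big).
\]
This bounds $\|w_2\|_{1+\alpha}$.

In general we apply this estimate, or the interior one, to $\chi w$, where $\chi$ runs through a fine partition of unity. Multiplication by $\chi$ commutes with $\lambda$. Freezing and commutators thus produce errors bounded by $\eps\|\chi w\|_{1+\alpha}+C\|w\|_{C^1}$, with $\eps$ small and with no dependence on $\lambda$. They are absorbed by interpolation, which proves \eqref{obl}.

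By \eqref{obl} with $\lambda=0$, the operators along the segment from $(a,b)$ to $(\mathbb I,\nu)$ have closed range and finite-dimensional kernel. So they have the same index \cite[Theorem IV.5.17]{Ka}, and the Neumann Laplacian has index zero.
\end{proof}

\begin{proposition}\label{prop-reg}
Let $h\in\cU\cap C^{1+\alpha}$, with $\cA(h)\in C^\alpha(\Sigma)$ and $\cB(h)\in C^{1+\alpha}(\pa\Sigma)$. Then $h\in C^{2+\alpha}(\Sigma)$, with a bound depending only on bounds for these three norms.
\end{proposition}

\begin{proof}
We have $\dv\pa_pL(x,h,\nabla h)=f\in C^\alpha$. Let $Y$ be a smooth vector field on $\Sigma$ tangent to $\pa\Sigma$, with flow $\Theta_\eps$. The function $h_\eps=h\circ\Theta_\eps$ solves equations of the same form, whose structure functions depend smoothly on $\eps$. Their right-hand sides are $f_\eps=(f\circ\Theta_\eps)\det\nabla\Theta_\eps$ and $\cB(h)\circ\Theta_\eps$. The quotient
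\[
\frac{f_\eps-f}\eps=\dv\Big(Y\int_0^1f_{\eps\tau}\,d\tau\Big)
\]
is bounded in $C^{\alpha-1}$, and $w=(h_\eps-h)/\eps$ is bounded in $C^\alpha$. Subtracting the equations, we see that $\dv(a_\eps\nabla w)$ is bounded in $C^{\alpha-1}$ and $b_\eps\cdot\nabla w$ is bounded in $C^\alpha(\pa\Sigma)$. Here $a_\eps$ and $b_\eps$ are the averages of $\pa_p^2L$ and $-\pa_pW$ over the segment from $h$ to $h_\eps$. By \eqref{struct} and \eqref{obl}, $w$ is bounded in $C^{1+\alpha}$, so $Y\cdot\nabla h\in C^{1+\alpha}$. This controls all second derivatives except $\pa_{x_d}^2h$ near $\pa\Sigma$, which we obtain from the equation.
\end{proof}

\section{Resolvent estimates}\label{sec-res}

In this section and the next we fix $h_*\in\cU\cap C^{1+\beta}$, of arbitrary size, and
\begin{equation}\label{alpha}
0<\alpha<\min(\beta,\alpha_*(h_*)),\qquad s=(\beta-\alpha)/3 .
\end{equation}
Let $K=K_{h_*}$ and $\cK=\cK_{h_*}$, and let $a=\pa_p^2L$ and $b=-\pa_pW$, evaluated along $h_*$. The linearization of \eqref{sys} that we use is
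\[
\cL_\lambda(\eta,\Phi)=\big(\lambda\eta-\cK\Phi,\ \ \cA'(h_*)\eta+[\Phi],\ \ \lambda\eta-\cB'(h_*)\eta\big).
\]
It maps $\mathcal X=C^{1+\alpha}(\Sigma)\times P$ into $\mathcal Y=P^\sharp\times C^{\alpha-1}(\Sigma)\times C^\alpha(\pa\Sigma)$. Note that
\begin{equation}\label{lot}
\|\cA'(h_*)\eta+\dv(a\nabla\eta)\|_{\alpha-1}+\|\cB'(h_*)\eta+b\cdot\nabla\eta\|_\alpha\leq C\|\eta\|_{C^1}.
\end{equation}
The length associated with $\lambda$ is $\ell=|\lambda|^{-1/3}$. We use the norms
\[
\|(\eta,\Phi)\|_{\mathcal X,\lambda}=\|\eta\|_{1+\alpha}+\ell^{3/2}\|\Phi\|_P,\qquad\|f\|_{\mathcal Y,\lambda}=\ell^{3/2}\|f_1\|_{P^\sharp}+\|f_2\|_{\alpha-1}+\|f_3\|_\alpha .
\]

\subsection{Pinned contact line}

\begin{proposition}\label{prop-pin}
Let $|\arg\lambda|\leq3\pi/4$ with $|\lambda|$ large. If $(v,\Phi)\in\mathcal X$ satisfies
\[
\lambda v-\cK\Phi=f_1,\qquad-\dv(a\nabla v)+[\Phi]=f_2,\qquad v|_{\pa\Sigma}=0,
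\]
then, with $C$ independent of $\lambda$,
\[
\|(v,\Phi)\|_{\mathcal X,\lambda}+\ell^{-1-\alpha}\|v\|_{L^\infty}\leq C\big(\ell^{3/2}\|f_1\|_{P^\sharp}+\|f_2\|_{\alpha-1}\big).
\]
\end{proposition}

\begin{proof}
Subtracting $\lambda^{-1}f_1(\mathbf 1_{\Omega^-})\psi_0$ from $v$, we may assume that $f_1\in P_0^\sharp$. This is harmless because $\ell^{2-\alpha}\leq\ell^{3/2}$. By Proposition \ref{prop-neu}(ii), $f_1$ then has a representation \eqref{Psharp} with $q=0$ and $\|H\|_M\leq C\|f_1\|_{P^\sharp}$. Writing $f_2=\dv G$, we have
\begin{align}
\int_\Omega(K\nabla\Phi+H)\cdot\nabla\zeta&=\lambda\int_\Sigma v[\zeta]&&\text{for }\zeta\in H^1(\Omega),\label{P1}\\
\int_\Sigma(a\nabla v+G)\cdot\nabla\psi&=-\int_\Sigma[\Phi]\psi&&\text{for }\psi\in H_0^1(\Sigma).\label{P2}
\end{align}
We must bound the solution by $\sd=\ell^{3/2}\|H\|_M+\|G\|_\alpha$. Define the local energy
\[
e(x,r)=\ell^3\int_{\Omega_r(x)}|\nabla\Phi|^2+\int_{\Sigma_r(x)}|\nabla v|^2 .
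\]

\emph{Step 1: $L^2$ bounds.} Take $\zeta=\overline\Phi$ and $\psi=\overline v$, and add $\lambda$ times the conjugate of \eqref{P2} to \eqref{P1}. The right-hand sides cancel. Since $|A_1+\lambda A_2|\geq c(A_1+|\lambda|A_2)$ for $A_1,A_2\geq0$, we obtain
\begin{equation}\label{glob}
e(x,r)\leq C\sd^2\quad\text{for all }x,r .
\end{equation}
Next, let $Q\subset\Sigma$ be a coordinate cube of side $\ell$ and let $\widehat Q=Q\times(-\ell,0)$. Let $\psi\geq0$ be a bump function adapted to $Q$, with integral one. Then $\|\nabla\mathsf E_\ell\psi\|_{L^2}^2\leq C\ell^{-d-1}$, and \eqref{P1} gives
\[
\ell^{d-2}\Big|\int_Qv\psi\Big|^2\leq C\ell^3\int_{\widehat Q}\big(|\nabla\Phi|^2+|H|^2\big).
\]
We combine this with Poincar\'e's inequality on $Q$ and sum over cubes, to get
\begin{equation}\label{L2}
\ell^{-2}\int_{\Sigma_r(x)}|v|^2\leq C\big(e(x,Cr)+r^{d+2\alpha}\sd^2\big)\quad\text{for }r\geq\ell .
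\end{equation}

\emph{Step 2: lengths above $\ell$.} We claim that there is $A\geq1$, independent of $\lambda$ and of the solution, such that
\begin{equation}\label{large}
e(x,r)\leq Ar^{d+2\alpha}\sd^2\quad\text{for }x\in\Sigma,\ r\geq A\ell .
\end{equation}
If not, there are $\lambda_j$ and solutions $(v_j,\Phi_j)$, which we normalize so that
\[
\sup_{x\in\Sigma,\ r\geq j\ell_j}r^{-d-2\alpha}e_j(x,r)=1,\qquad\sd_j^2\leq1/j .
\]
Choose $x_j$ and $r_j\geq j\ell_j$ with $e_j(x_j,r_j)\geq\frac12r_j^{d+2\alpha}$. By \eqref{glob}, $r_j\to0$. Along a subsequence $x_j\to x_\infty$, and $\dist(x_j,\pa\Sigma)/r_j$ either tends to infinity or stays bounded. Let $x_j'$ be $x_j$ in the first case and the nearest point of $\pa\Sigma$ in the second. In coordinates near $x_\infty$ put
\[
\tilde v_j(x)=r_j^{-1-\alpha}v_j(x_j'+r_jx),\qquad\tilde\Phi_j(z)=\ell_j^{3/2}r_j^{-\frac12-\alpha}\big(\Phi_j(x_j'+r_jz)-c_j\big).
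\]
With one phase, $c_j=0$. With two phases, $c_j$ is chosen so that $\tilde\Phi_j$ has zero mean on the upper part of $B_1$. For each $R\geq1$ and all large $j$, the rescaled domains do not depend on $j$ inside $B_R$, and
\begin{equation}\label{growth}
\int_{B_R}|\nabla\tilde\Phi_j|^2\,dz+\int_{B_R}|\nabla\tilde v_j|^2\,dx\leq CR^{d+2\alpha}.
\end{equation}
For some fixed $R=R_1$, the left-hand side is bounded below by a positive constant.

With $\Lambda_j=(r_j/\ell_j)^{3/2}\to\infty$ and $\vartheta_j=\arg\lambda_j$, the equations become
\begin{align}
\int(\tilde K_j\nabla\tilde\Phi_j+\tilde H_j)\cdot\nabla\zeta\,dz&=e^{i\vartheta_j}\Lambda_j\int\tilde v_j[\zeta]\,dx,\label{Q1}\\
\int(\tilde a_j\nabla\tilde v_j+\tilde G_j)\cdot\nabla\psi\,dx&=-\Lambda_j\int[\tilde\Phi_j]\psi\,dx,\label{Q2}
\end{align}
where $\tilde H_j=\ell_j^{3/2}r_j^{1/2-\alpha}H_j(x_j'+r_j\,\cdot)$ and $\tilde G_j=r_j^{-\alpha}(G_j(x_j'+r_j\,\cdot)-G_j(x_j'))$. Both tend to zero in $L^2(B_R)$ for each $R$, since $\sd_j\to0$. The coefficients converge locally uniformly to their values at $x_\infty$. By \eqref{L2},
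\[
\int_{B_R}|\tilde v_j|^2\leq C(\ell_j/r_j)^2R^{d+2\alpha}\to0 .
\]
Dividing \eqref{Q2} by $\Lambda_j$ shows that $[\tilde\Phi_j]\to0$ in the sense of distributions. Together with \eqref{growth}, the choice of $c_j$ and Poincar\'e's inequality, this bounds $\tilde\Phi_j$ in $H^1$ on bounded parts of each side.

A subsequence of $\tilde\Phi_j$ thus converges on bounded sets, weakly in $H^1$ and strongly in $L^2$, to some $\Psi$ with $[\Psi]=0$. Taking $[\zeta]=0$ in \eqref{Q1}, we see that $\Psi$ solves (T) in every ball, after a linear change of variables. Its energy in $B_R$ is $O(R^{d+2\alpha})$, and $\alpha<\alpha_*$. Letting $R\to\infty$ in \eqref{decayT} gives $\nabla\Psi=0$. The condition $[\Psi]=0$ and the normalization then give $\Psi=0$.

Let $\chi$ be a cut-off function equal to $1$ on $B_{R_1}$. Take $\zeta=\chi^2\overline{\tilde\Phi}_j$ and $\psi=\chi^2\overline{\tilde v}_j$, and add $e^{i\vartheta_j}$ times the conjugate of \eqref{Q2} to \eqref{Q1}. The terms with $\Lambda_j$ cancel exactly. Since $\tilde\Phi_j$, $\tilde v_j$, $\tilde H_j$ and $\tilde G_j$ tend to zero in $L^2$ on the support of $\chi$, we are left with
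\[
\int\chi^2\tilde K_j\nabla\tilde\Phi_j\cdot\nabla\overline{\tilde\Phi}_j\,dz+e^{i\vartheta_j}\int\chi^2\tilde a_j\nabla\tilde v_j\cdot\nabla\overline{\tilde v}_j\,dx\to0 .
\]
As $|\vartheta_j|\leq3\pi/4$, both integrals tend to zero. This contradicts the lower bound at $R_1$ and proves \eqref{large}. By the monotonicity of $e$ in $r$ and by \eqref{L2},
\begin{equation}\label{large2}
e(x,r)+\ell^{-2}\int_{\Sigma_r(x)}|v|^2\leq Cr^{d+2\alpha}\sd^2\quad\text{for all }r\geq\ell .
\end{equation}

\emph{Step 3: lengths below $\ell$.} Put $Y=\ell^{-1-\alpha}\|v\|_{L^\infty}$, which is finite. We apply Proposition \ref{prop-neu}(i) with $R=\ell$ and $q=\lambda v$. Together with \eqref{large2}, it gives
\[
\ell^{3/2}\|\nabla\Phi\|_M\leq C(\sd+Y).
\]
By \eqref{trace}, the oscillation of $[\Phi]$ on $\Sigma_\ell(x)$ is at most $C\ell^{\alpha-1}(\sd+Y)$. Now test \eqref{P2} with a bump function $\psi$ of integral one at scale $\ell$, supported in $\Sigma_\ell(x)\setminus\pa\Sigma$. We may replace $G$ by $G-G(x)$, and \eqref{large2} yields $|\int[\Phi]\psi|\leq C\ell^{\alpha-1}\sd$. Hence
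\[
\ell^{1-\alpha}\|[\Phi]\|_{L^\infty}\leq C(\sd+Y).
\]
The local $C^{1+\alpha}$ estimates for the Dirichlet problem \eqref{P2}, see \cite[Section 8.11]{GiTr}, rescaled to balls of radius $\ell$, now give
\[
\|v\|_{1+\alpha}+\ell^{-\alpha}\|\nabla v\|_{L^\infty}\leq C\big(Y+\|G\|_\alpha+\ell^{1-\alpha}\|[\Phi]\|_{L^\infty}\big)\leq C(\sd+Y).
\]
Finally, we compare $v(x)$ with its mean on $\Sigma_{\eps\ell}(x)$ and use \eqref{large2}. We get
\[
Y\leq C_\eps\sd+C\eps\ell^{-\alpha}\|\nabla v\|_{L^\infty}\leq C_\eps\sd+C\eps Y .
\]
For small $\eps$ this gives $Y\leq C\sd$, and the three preceding estimates finish the proof.
\end{proof}

\subsection{Moving contact line}

\begin{theorem}\label{thm-res}
There are $\lambda_0\geq1$, $\vartheta_0>0$ and $C$ such that, for $|\lambda|\geq\lambda_0$ and $|\arg\lambda|\leq\frac\pi2+\vartheta_0$, the operator $\cL_\lambda:\mathcal X\to\mathcal Y$ is invertible and
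\begin{align}
\|\cL_\lambda^{-1}f\|_{\mathcal X,\lambda}&\leq C\|f\|_{\mathcal Y,\lambda},\label{res}\\
\|\cL_\lambda^{-1}(0,f_2,f_3)\|_{\mathcal X,\lambda}&\leq C|\lambda|^{-s}\big(\|f_2\|_{\beta-1}+\|f_3\|_\beta\big).\label{res2}
\end{align}
\end{theorem}

\begin{proof}
Take $\vartheta_0$ from Proposition \ref{prop-obl}. Let $\cL_\lambda(\eta,\Phi)=f$ and put $\sd=\|f\|_{\mathcal Y,\lambda}+\|\eta\|_{C^1}$. Split $\eta=v+w$, where $\dv(a\nabla w)=0$ and $w=\eta$ on $\pa\Sigma$. The third equation and the maximum principle give
\[
|\lambda|\,\|w\|_{L^\infty}\leq C\sd .
\]
The pair $(v,\Phi)$ solves the pinned problem with $f_1-\lambda w$ in place of $f_1$, and with $f_2$ modified by the terms in \eqref{lot}. By Proposition \ref{prop-pin},
\[
\|(v,\Phi)\|_{\mathcal X,\lambda}+\ell^{-1-\alpha}\|v\|_{L^\infty}\leq C\sd .
\]
Using the third equation again, we get $\|\lambda w+b\cdot\nabla w\|_{C^\alpha(\pa\Sigma)}\leq C\sd$. Then \eqref{obl} gives $\|w\|_{1+\alpha}\leq C\sd$. Altogether,
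\[
\|(\eta,\Phi)\|_{\mathcal X,\lambda}+\ell^{-1-\alpha}\|\eta\|_{L^\infty}\leq C\sd .
\]
By interpolation, $\|\eta\|_{C^1}\leq C\ell^\alpha\sd$. For small $\ell$ this term is absorbed, and we obtain $\|(\eta,\Phi)\|_{\mathcal X,\lambda}\leq C\|f\|_{\mathcal Y,\lambda}$.

For fixed $\lambda$, the operator $\cL_\lambda$ differs from $(\eta,\Phi)\mapsto(-\cK\Phi,-\dv(a\nabla\eta),b\cdot\nabla\eta)$ by a compact operator. This follows from \eqref{lot}, \eqref{trace} and the Arzel\`a--Ascoli theorem. By Propositions \ref{prop-neu}(ii) and \ref{prop-obl}, $\cL_\lambda$ has index zero. It is injective, hence invertible, and \eqref{res} holds.

To prove \eqref{res2}, write $f_2=\dv G$, extend $f_3$ to $\Sigma$, and assume that $\|G\|_\beta+\|f_3\|_\beta\leq1$. Let $G^\ell$ and $f_3^\ell$ be mollifications at scale $\ell$. They differ from $G$ and $f_3$ by $O(\ell^{\beta-\alpha})$ in $C^\alpha$, and their $C^r$ norms are $O(\ell^{\beta-r})$ for $r\geq\beta$. Put
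\[
U_1=(\eta_1,\Phi_1)=\big(\lambda^{-1}f_3^\ell,\ \mathsf E_\ell\dv G^\ell\big).
\]
The gradient of $\Phi_1$ is $O(\ell^{\beta-2})$ and is supported in a layer of thickness $\ell$. So $\|\Phi_1\|_P\leq C\ell^{\beta-\alpha-3/2}$ and $\|U_1\|_{\mathcal X,\lambda}\leq C\ell^{\beta-\alpha}$. Moreover,
\[
\cL_\lambda U_1-(0,f_2,f_3)=\big(f_3^\ell-\cK\Phi_1,\ \ \cA'(h_*)\eta_1+\dv(G^\ell-G),\ \ f_3^\ell-f_3-\cB'(h_*)\eta_1\big)
\]
is $O(\ell^{\beta-\alpha})$ in the norm $\|\cdot\|_{\mathcal Y,\lambda}$. Since $\ell^{\beta-\alpha}=|\lambda|^{-s}$, \eqref{res2} follows from \eqref{res}.
\end{proof}

\section{Construction of solutions}\label{sec-constr}

\subsection{The linear problem}
Let $Y$ be a Banach space, $0<T\leq1$ and $0<r<1$. We denote by $\cN_T^r(Y)$ the space of $f\in L^2(-\infty,T;Y)$ that vanish for $t<0$ and satisfy
\[
\|f\|_{\cN_T^r}=\sup_{\tau>0}\tau^{-r}\|f-f(\cdot-\tau)\|_{L^2(-\infty,T;Y)}<\infty .
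\]
Its properties are listed in Lemma \ref{lem-time}. The factor $\ell^{3/2}=|\lambda|^{-1/2}$ in Section \ref{sec-res} corresponds to half a time derivative, so we set
\begin{align*}
\mathbb X_T&=\cN_T^{s+1/2}(C^{1+\alpha}(\Sigma))\times\cN_T^s(P),\\
\mathbb Y_T&=\cN_T^s(P^\sharp)\times\cN_T^{s+1/2}\big(C^{\alpha-1}(\Sigma)\times C^\alpha(\pa\Sigma)\big).
\end{align*}
Let $\cL$ be the operator $\cL_\lambda$ with $\pa_t$ in place of $\lambda$.

\begin{proposition}\label{prop-lin}
Let $f\in\mathbb Y_T$, $f_2^0\in C^{\beta-1}(\Sigma)$ and $f_3^0\in C^\beta(\pa\Sigma)$. There is exactly one $U\in\mathbb X_T$ such that
\[
\cL U=f+\mathbf 1_{t>0}\,(0,f_2^0,f_3^0)
\]
as $\mathcal Y$-valued distributions on $(-\infty,T)$. With $C$ independent of $T\leq1$, it satisfies
\[
\|U\|_{\mathbb X_T}\leq C\big(\|f\|_{\mathbb Y_T}+\|f_2^0\|_{\beta-1}+\|f_3^0\|_\beta\big).
\]
\end{proposition}

\begin{proof}
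Extend $f$ by even reflection about $T$, and replace $\mathbf 1_{t>0}$ by $\mathbf 1_{(0,2)}$. Let $\hat f(\lambda)$ be the Laplace transform of the resulting right-hand side, and let $U$ be the inverse Laplace transform of $\cL_\lambda^{-1}\hat f(\lambda)$. This function is holomorphic and polynomially bounded for $\operatorname{Re}\lambda>\lambda_0$, so $U$ vanishes for $t<0$. It solves the equation.

The bounds \eqref{res} and \eqref{res2} hold in a sector. By Cauchy's estimates they imply the symbol bounds of Lemma \ref{lem-mult} on the line $\operatorname{Re}\lambda=2\lambda_0$, with the following orders:
\[
\begin{array}{c|ccc}
&f_1&(f_2,f_3)&(f_2^0,f_3^0)\\\hline
\eta&-1/2&0&-s\\
\Phi&0&1/2&1/2-s
\end{array}
\]
After multiplication by $e^{-2\lambda_0t}$, the three inputs belong to $B_{2,\infty}^s$, $B_{2,\infty}^{s+1/2}$ and $B_{2,\infty}^{1/2}$ in time. Hence $e^{-2\lambda_0t}\eta\in B_{2,\infty}^{s+1/2}$ and $e^{-2\lambda_0t}\Phi\in B_{2,\infty}^s$, which gives the estimate.

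If $\cL U=0$ on $(-\infty,T)$, extend $U$ by reflection. Then $\cL U$ is supported in $[T,2T]$, and \eqref{res} gives $\|\widehat U(\lambda)\|\leq C|\lambda|^Ce^{-T\operatorname{Re}\lambda}$ for $\operatorname{Re}\lambda>\lambda_0$. So $U=0$ for $t<T$.
\end{proof}

By uniqueness, real data give real solutions.

\subsection{The nonlinear problem}

\begin{proposition}\label{prop-loc}
There are $\eps_0,T>0$ such that each $h_0$ with $\|h_0-h_*\|_{1+\beta}<\eps_0$ is the datum of a classical solution $h(\cdot\,;h_0)$, defined on an interval containing $(0,T]$. The map $h_0\mapsto h\in C([0,T];C^{1+\alpha})$ is smooth. For each $t_1>0$, the norm $\|h(t;h_0)\|_{2+\alpha}$ is bounded uniformly in $t\in[t_1,T]$ and in $h_0$.
\end{proposition}

\begin{proof}
We introduce a parameter $\mu$ with $|\mu-1|<\eps_0$, and multiply the right-hand sides of the two evolution equations in \eqref{sys} by $\mu$. Write $h=h_0+\eta$ and extend $U=(\eta,\Phi)$ by zero to $t<0$. The system becomes
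\begin{equation}\label{fix}
\cL U=\cR(U)+\mathbf 1_{t>0}\,\big(0,-\cA(h_0),\mu\cB(h_0)\big),
\end{equation}
where
\begin{align*}
\cR_1&=(\mu\cK_{h_0+\eta}-\cK_{h_*})\Phi,\\
\cR_2&=\cA'(h_*)\eta-\cA(h_0+\eta)+\cA(h_0),\\
\cR_3&=\mu\cB(h_0+\eta)-\mu\cB(h_0)-\cB'(h_*)\eta .
\end{align*}
The maps $\cA$, $\cB$ and $h\mapsto\cK_h$ are built from smooth pointwise functions of $(h,\nabla h)$. They are therefore smooth on $\cU\cap C^{1+\alpha}$, with values in $C^{\alpha-1}$, in $C^\alpha(\pa\Sigma)$ and in the bounded operators $P\to P^\sharp$, and their derivatives are bounded on bounded sets. Also, $\cA(h_0)$ and $\cB(h_0)$ are bounded in $C^{\beta-1}$ and $C^\beta$.

\emph{Fixed point.} Choose $R$ so that the solution of \eqref{fix} with $\cR$ omitted has norm at most $R/4$. Let $T'\leq2T\leq1$. On the ball of radius $R$ in $\mathbb X_{T'}$, Lemma \ref{lem-time} gives $\sup_t\|\eta\|_{1+\alpha}\leq CRT^s$. So $h$ stays close to $h_*$ if $\eps_0$ and $T$ are small. By the same lemma, $\cR$ is a smooth function of $(U,h_0,\mu)$ with values in $\mathbb Y_{T'}$. We have $\cR(0)=0$ and
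\begin{equation}\label{lip}
\|\cR'(U)\|_{\mathbb X_{T'}\to\mathbb Y_{T'}}\leq C(\eps_0+RT^s).
\end{equation}
Indeed, the derivative of $\cR_2$ in the direction $(\eta_1,\Phi_1)$ is
\[
\big(\cA'(h_*)-\cA'(h_0)\big)\eta_1-\big(\cA'(h_0+\eta)-\cA'(h_0)\big)\eta_1 .
\]
The first operator is constant in time and of size $O(\eps_0)$. The second is $O(R)$ in $\cN_{T'}^{s+1/2}$, and the product estimate supplies the factor $T^s$. The derivative of $\cR_3$ and the term $(\mu\cK_{h_0+\eta}-\cK_{h_*})\Phi_1$ are treated in the same way. The remaining term, $\mu(\cK'_{h_0+\eta}\eta_1)\Phi$, is a product of elements of $\cN_{T'}^{s+1/2}$ and $\cN_{T'}^s$, and has norm at most $CRT^s\|\eta_1\|$.

For small $\eps_0$ and $T$, Proposition \ref{prop-lin} and \eqref{lip} turn \eqref{fix} into a fixed point equation for a map with Lipschitz constant $1/2$. Thus
\begin{equation}\label{uniqball}
\text{for each }T'\leq2T,\text{ \eqref{fix} has exactly one solution with }\|U\|_{\mathbb X_{T'}}\leq R .
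\end{equation}
Its norm is at most $R/2$. By the implicit function theorem it depends smoothly on $(h_0,\mu)$, with bounded first derivatives.

\emph{Regularity.} Let $U$ be the solution for $\mu=1$ on $(-\infty,2T)$. For $\mu$ near $1$, the function $U(\mu\,\cdot)$ solves \eqref{fix} with parameter $\mu$ and has norm at most $R$ in $\mathbb X_T$. By \eqref{uniqball},
\[
h(\mu t;h_0)=h_0+\eta(t;h_0,\mu)\quad\text{for }0\leq t\leq T.
\]
It follows that $h$ is smooth in $t>0$ with values in $C^{1+\alpha}$, and that $\|\pa_th(t)\|_{1+\alpha}\leq C/t$. The potential is determined by
\begin{equation}\label{Phi}
\cK_h\Phi=\pa_th,\qquad\int_\Sigma[\Phi]\psi_0=-\langle\cA(h),\psi_0\rangle .
\end{equation}
By Proposition \ref{prop-neu}(ii), it is smooth in $t>0$ with values in $P$, and $\|\Phi(t)\|_P\leq C/t$. So \eqref{sys} holds at every positive time, with $\cA(h)=-[\Phi]\in C^\alpha$ and $\cB(h)=\pa_th\in C^{1+\alpha}$. Proposition \ref{prop-reg} gives the $C^{2+\alpha}$ bound. By interpolation $\nabla^2h$ is continuous in $(t,x)$, so $h$ is of class $C^2$. Finally, $\Phi(t)\in C^1(\overline{\Omega^\pm})$ by Proposition \ref{prop-neu}(iii).
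\end{proof}

\section{Main results}\label{sec-main}

\subsection{Well-posedness}

\begin{proof}[Proof of Theorem \ref{thm-wp}]
Local existence follows from Lemma \ref{lem-chart} and Proposition \ref{prop-loc}. In the proof of uniqueness we may assume $\beta\leq1/4$, so that $s+\frac12<1-\alpha$.

Let $(h,\Phi)$ be a classical solution and let $t_0>0$. Near $t_0$, the $C^2$ regularity of $h$ has two consequences. First, $h$ is H\"older continuous of exponent $1-\alpha$ in time with values in $C^{1+\alpha}$. Second, $h\in C^1(\Sigma)$ and $\pa_th\in L^\infty(\Sigma)$ are Lipschitz functions of time. By \eqref{Phi} and Proposition \ref{prop-neu}(ii), so is $\Phi\in P$. Therefore
\[
\mathbf 1_{t>0}\,\big(h(t_0+t)-h(t_0),\ \Phi(t_0+t)\big)
\]
belongs to $\mathbb X_{T'}$, and its norm tends to zero with $T'$. Suppose that $h(t_0)$ lies in the neighborhood given by Proposition \ref{prop-loc} for some $h_*$. Then \eqref{uniqball} shows that
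\begin{equation}\label{restart}
h(t_0+t)=h(t;h(t_0))\quad\text{for small }t>0 .
\end{equation}
Taking $h_*=h(t_0)$, we see that two classical solutions which agree at a positive time agree shortly afterwards. By continuity, they agree as long as both exist.

Now let $h$ be any classical solution with datum $h_0$. Decreasing $\beta$, we may assume that $h(t_0)\to h_0$ in $C^{1+\beta}$ as $t_0\downarrow0$. Take $h_*=h_0$. For small $t_0$, \eqref{restart} holds for small $t$, and so for all $t\leq T$ at which both sides are defined. Letting $t_0\downarrow0$ and using the continuous dependence in Proposition \ref{prop-loc}, we get $h(t)=h(t;h_0)$. This proves uniqueness, and with it (i) and (ii).

If $\Gamma(t_j)$ converges in $C^{1+}$ to an interface, Proposition \ref{prop-loc} at the limit shows that the solutions starting from $\Gamma(t_j)$ exist for a time independent of $j$, for large $j$. This proves (iii).
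\end{proof}

\subsection{Stability and convergence}

\begin{proof}[Proof of Theorem \ref{thm-stab}]
\emph{Accumulation points.} Let $\Gamma(t_j)\to\Gamma_\infty$ in $C^{1+}$, with $t_j\to\infty$. Since $E$ decreases, $E(\Gamma(t))\downarrow E(\Gamma_\infty)$. By continuous dependence, the solution with datum $\Gamma_\infty$ has constant energy. So its dissipation vanishes and it is stationary. Hence $\Gamma_\infty$ is of class $C^{2+\alpha}$, satisfies Young's law, and has constant $\sigma\kappa+\fg z_{d+1}$. By Schauder theory it is smooth, so it is an equilibrium.

\emph{Trapping.} Let $\Sigma=\Gamma_s$ satisfy \eqref{H}, and take $\eps_0$ and $T$ from Proposition \ref{prop-loc} with $h_*=0$. Let $\mathcal O$ be the set of zero-mean functions with $\|h\|_{C^2}\leq\eps$. Here $\eps$ is so small that \eqref{loj} and $\|h\|_{1+\beta}<\eps_0$ hold on $\mathcal O$. Consider a solution with $\int_\Sigma h_0=0$ such that
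\begin{equation}\label{above}
E(h(t))\geq E(0)\quad\text{whenever }h(t)\in\mathcal O .
\end{equation}
We claim that, if $\|h_0\|_{1+\beta}$ is small enough in terms of $\eps$, the solution is global, satisfies $\|h\|_{C^1}\leq\eps$, and converges in $C^2$.

Since $\|h\|_{L^2}^2\leq\|h\|_*\|h\|_{H^1}$, interpolation gives $\theta_1>0$ such that
\begin{equation}\label{interp}
\|h\|_{C^2}\leq C\|h\|_*^{\theta_1}\|h\|_{2+\alpha}^{1-\theta_1}
\end{equation}
for functions of zero mean. The solution with datum $0$ is $0$. So $h$ is as small as we wish in $C([0,T];C^{1+\alpha})$, while $\|h\|_{2+\alpha}\leq C_1$ on $[T/2,T]$. By \eqref{interp} we may assume that $\|h\|_{C^2}\leq\eps/2$ on $[T/2,T]$.

Let $t_*>T$ be the supremum of the times $t$ such that $h\in\mathcal O$ on $[T/2,t]$. Restarting at time $t-T/2$ shows that the solution exists and satisfies $\|h(t)\|_{2+\alpha}\leq C_1$ for $T\leq t<t_*+T/2$. Put $E_0(t)=E(h(t))-E(0)$, which is nonnegative on $[T,t_*)$. While $E_0>0$, \eqref{grad} and \eqref{loj} give
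\[
-\frac d{dt}E_0^\theta=\theta E_0^{\theta-1}\cD\geq cE_0^{\theta-1}\|E'(h)\|_*\|\pa_th\|_*\geq c\|\pa_th\|_* .
\]
If $E_0$ reaches zero, the solution is stationary from then on. In both cases
\begin{equation}\label{length}
\int_t^{t_*}\|\pa_th\|_*\leq CE_0(t)^\theta\leq C\big(E(h_0)-E(0)\big)^\theta\quad\text{for }T\leq t<t_* .
\end{equation}
For small $h_0$, \eqref{interp} now gives $\|h\|_{C^2}\leq\eps/2$ on $[T,t_*)$. So $t_*=\infty$. By \eqref{length} and \eqref{interp}, $h(t)$ converges in $C^2$, and the claim is proved.

The limit $h_\infty$ is an equilibrium, and $E(h_\infty)=E(0)$ by \eqref{loj}. In the nondegenerate case, Proposition \ref{prop-loj} gives $h_\infty=0$ and $\frac d{dt}E_0\leq-cE_0$. Then \eqref{length} and \eqref{interp} give exponential convergence.

\emph{Conclusion.} If $\Gamma_s$ is a local minimizer, \eqref{above} holds for small $\eps$. This proves stability and (ii). In the situation of (iii), \eqref{above} holds with $\Gamma_s=\Gamma_\infty$ for the solution restarted at $t_j$. Taking $j$ large proves (iii).

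If $\Gamma_s$ is not a local minimizer, there are arbitrarily small $h_0$ of zero mean with $E(h_0)<E(0)$. Suppose that the corresponding solution is global and stays in the $C^1$ ball where \eqref{loj} holds. Then $\cD\geq c|E(h_0)-E(0)|^{2-2\theta}$ for all times, so $E\to-\infty$, which is impossible in that ball. Thus $\Gamma_s$ is not stable. In fact, by Proposition \ref{prop-loc}, these solutions leave a fixed $C^{1+\beta}$ neighborhood of $\Gamma_s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Use the chart $X(x,y)=x+y\,e_{d+1}/N_{d+1}(x)$. Its height function is a fixed smooth positive multiple of the vertical displacement. In terms of a vertical displacement $\psi$, the second variation at the graph of any $h$ is at least
\[
\int_D\Big(\frac{\sigma|\nabla\psi|^2}{(1+|\nabla h|^2)^{3/2}}+\fg\psi^2\Big).
\]
This is positive for $\psi\neq0$ of zero mean. So $h_s$ is a nondegenerate local minimizer, and Theorem \ref{thm-stab} applies.
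\end{proof}

\subsection{Nonexistence for $C^1$ data}
The obstruction is that a Lipschitz minimal graph cannot span a corner lying in the wall. The proof of this fact is a standard use of Harnack's inequality.

\begin{lemma}\label{lem-min}
Let $p\in\R$ and $\eps>0$. No Lipschitz function $w$ on $\{x_2\geq0\}\subset\R^2$ solves the minimal surface equation in $\{x_2>0\}$ with $w(x_1,0)=px_1+\eps|x_1|$.
\end{lemma}

\begin{proof}
Suppose that $w$ exists. Then $w-px_1\geq\eps|x_1|-Cx_2$, so $m=\inf_{x_2>0}(w-px_1)/x_2$ is finite. The function $\tilde w=w-px_1-mx_2$ is nonnegative. As a difference of two Lipschitz solutions, it solves a uniformly elliptic linear equation in divergence form. For small $c>0$ we have $\tilde w\geq c|x|$ in the sectors $\{x_2\leq c|x_1|\}$. Harnack's inequality \cite[Theorem 8.20]{GiTr}, applied along half circles centered at the origin, gives $\tilde w\geq c'|x|\geq c'x_2$ everywhere, with $c'>0$. This contradicts the definition of $m$.
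\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-ill}]
In this proof $h$ denotes the vertical height over $D$. Choose coordinates so that $0\in\pa D$, with inner normal $e_2$. Choose $\delta_1>0$ with $a_1+2\delta_1<h_s<a_2-2\delta_1$. Given a small $\eps>0$, let $\mathcal F$ be the set of even convex functions $f\in C^1(\R)$ with $f(0)=0$ and $|f'|\leq\eps$. We consider the data
\[
h_0=h_s+f(x_1),\qquad f\in\mathcal F,
\]
which satisfy $\|h_0-h_s\|_{C^1}\leq C\eps<\delta_1$. Call $f$ \emph{$(A,T)$-solvable} if there is a classical solution on $(0,T)$ made of graphs with $|h-h_s|\leq\delta_1$ and $|\nabla h|\leq A$, such that $h(t)\to h_0$ in $H^1(D)$. The convergence is then also uniform. It suffices to find $f\in\mathcal F$ that is not $(A,T)$-solvable for any $A$ and $T\leq1$.

\emph{Step 1: a priori bounds.} Let $f$ be $(A,T)$-solvable. In this step, constants depend on $A$ but not on $f$. The contact law gives
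\begin{equation}\label{i1}
|h(t)-h_0|\leq Ct\quad\text{on }\pa D .
\end{equation}
Since $f$ is convex, $\nabla h_0/\sqrt{1+|\nabla h_0|^2}$ is bounded in $BV(D)$. The energy equality, the convexity of the area and an integration by parts then give
\[
\int_0^t\cD=E(h_0)-E(h(t))\leq C\|h(t)-h_0\|_{L^\infty}\leq C .
\]
As in Proposition \ref{prop-energy}, $\|\pa_th\|_*\leq C\sqrt\cD$. Hence $\|h(t)-h_0\|_{L^2}^2\leq C\|h(t)-h_0\|_*\leq Ct^{1/2}$. For functions on $D\subset\R^2$ with bounded Lipschitz norm, $\|\cdot\|_{L^\infty}^4\leq C\|\cdot\|_{L^2}^2$. We conclude that
\begin{equation}\label{i2}
\int_0^t\cD\leq Ct^{1/8}.
\end{equation}
In three dimensions the trace maps $H^1$ into $L^4$, uniformly over our Lipschitz graphs. By \eqref{LY}, $\kappa$ therefore differs from a constant by $O(1+\sqrt\cD)$ in $L^4(D)$. The integral of $\kappa=-\dv(\nabla h/\sqrt{1+|\nabla h|^2})$ against a fixed test function is bounded. So
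\begin{equation}\label{i3}
\|\kappa(t)\|_{L^4(D)}\leq C\big(1+\sqrt{\cD(t)}\big).
\end{equation}

\emph{Step 2: rounded corners.} We claim that for all $A$, $T\leq1$ and $\eps'\in(0,\eps]$ there is $\tau=\tau(A,T,\eps')\in(0,T)$ such that no $f\in\mathcal F$ with $f'=\eps'$ on $[\tau,T]$ is $(A,T)$-solvable.

Otherwise there are such functions $f_j$, with $\tau_j\to0$, and solutions $h_j$. By \eqref{i2} there is $t_j\leq\tau_j$ with $\cD_j(t_j)\leq C\tau_j^{-7/8}$. Put
\[
r_j=\tau_j^{15/16},\qquad w_j(x)=\frac{h_j(t_j,r_jx)-h_j(t_j,0)}{r_j}.
\]
The $w_j$ are uniformly Lipschitz. We extend them to $\R^2$ and pass to a locally uniform limit $w$. We have $|f_j(x_1)-\eps'|x_1||\leq\eps\tau_j$ for $|x_1|\leq T$, and $\tau_j/r_j\to0$. So \eqref{i1} gives
\[
w(x_1,0)=\pa_1h_s(0)\,x_1+\eps'|x_1| .
\]
By \eqref{i3}, the mean curvature of the graph of $w_j$ has $L^4$ norm at most
\[
Cr_j^{1/2}\big(1+\tau_j^{-7/16}\big)\leq C\tau_j^{1/32}\to0 .
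\]
Testing the curvature equation with a cut-off function times $w_j-w$, and using the strict monotonicity of $p\mapsto p/\sqrt{1+|p|^2}$ on bounded sets, we get $w_j\to w$ in $H^1_{\rm loc}(\{x_2>0\})$. So $w$ solves the minimal surface equation. This contradicts Lemma \ref{lem-min} and proves the claim.

\emph{Step 3: the datum.} Define $T_1=1$, $\tau_j=\tau(j,T_j,\eps/j)$ and $T_{j+1}=\tau_j/2$. There is $f\in\mathcal F$ with $f'=\eps/j$ on $[\tau_j,T_j]$ for every $j$: interpolate $f'$ linearly in the gaps, and note that $f'$ tends to zero at the origin. If $f$ were $(A,T)$-solvable, it would be $(j,T_j)$-solvable for large $j$. This contradicts the choice of $\tau_j$.
\end{proof}

\appendix

\section{Technical estimates}\label{app}

\begin{lemma}[{\cite[Chapter III, Lemma 2.1]{Gi}}]\label{lem-iter}
Let $I\geq0$ be nondecreasing on $(0,R_0]$, let $0<m<m'$, and suppose that
\[
I(r)\leq A\big((r/R)^{m'}+\eps\big)I(R)+BR^m\quad\text{for }r\leq R\leq R_0 .
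\]
If $\eps$ is small in terms of $A,m,m'$, then $I(r)\leq C(A,m,m')\,r^m(R^{-m}I(R)+B)$ for $r\leq R\leq R_0$.
\end{lemma}

\begin{lemma}[{\cite[Theorem 6.2]{Am}}]\label{lem-mult}
Let $Y_1,Y_2$ be Banach spaces. Let $\mathfrak m(\tau):Y_1\to Y_2$ be bounded operators, depending smoothly on $\tau\in\R$, with $\|\mathfrak m^{(j)}(\tau)\|\leq C(1+|\tau|)^{m-j}$ for $j=0,1,2$. Then the Fourier multiplier $\mathfrak m$ is bounded from $B_{2,\infty}^{r}(\R;Y_1)$ to $B_{2,\infty}^{r-m}(\R;Y_2)$ for every $r\in\R$.
\end{lemma}

For $0<r<1$, the space $B_{2,\infty}^r(\R;Y)$ is described by first differences in $L^2$, and for $0<s<1/2$ it holds that $B_{2,\infty}^{s+1/2}(\R;Y)\subset C^s(\R;Y)$; see \cite{Am}.

\begin{lemma}\label{lem-time}
Let $0<s<1/2$ and $r\in\{s,s+\frac12\}$. The following statements hold with constants independent of $T\leq1$.
\begin{enumerate}
\item[(i)] $\|f\|_{L^2}\leq T^r\|f\|_{\cN_T^r}$, and even reflection about $T$ is bounded from $\cN_T^r$ to $B_{2,\infty}^r(\R)$.
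\item[(ii)] $\|f(t)-f(t')\|\leq C|t-t'|^s\|f\|_{\cN_T^{s+1/2}}$. In particular, $\|f\|_{L^\infty}\leq CT^s\|f\|_{\cN_T^{s+1/2}}$.
\item[(iii)] For a bounded bilinear product, $\|f_1f_2\|_{\cN_T^r}\leq CT^s\|f_1\|_{\cN_T^{s+1/2}}\|f_2\|_{\cN_T^r}$.
\item[(iv)] Let $\mathcal G$ be a smooth map on a ball of $Y$, with all derivatives bounded. On the set where $h_0+\eta$ takes values in a smaller concentric ball, the map
\[
(h_0,\eta)\in Y\times\cN_T^{s+1/2}(Y)\ \mapsto\ \mathcal G(h_0+\eta)-\mathcal G(h_0)\in\cN_T^{s+1/2}
\]
is smooth, and its value has norm at most $C\|\eta\|_{\cN_T^{s+1/2}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For the first bound take $\tau=T$ in the definition. For the reflection, the only new differences are those across $T$. With $J=(T-\tau,T)$, the square of their $L^2$ norm is at most
\[
4\inf_c\int_J\|f-c\|^2\leq\frac4\tau\int_J\int_J\|f(t)-f(t')\|^2\,dt\,dt'\leq C\tau^{2r}\|f\|_{\cN_T^r}^2 .
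\]

(ii) This follows from (i), the embedding above and $f(0)=0$.

(iii) Let $\delta_\tau f=f-f(\cdot-\tau)$. Then $\delta_\tau(f_1f_2)=f_1\,\delta_\tau f_2+(\delta_\tau f_1)f_2(\cdot-\tau)$. The first term is bounded using (ii). We bound the second by $\|\delta_\tau f_1\|_{L^\infty}\|f_2\|_{L^2}$ if $r=s$, and by $\|\delta_\tau f_1\|_{L^2}\|f_2\|_{L^\infty}$ if $r=s+\frac12$. Then we apply (i) and (ii).

(iv) The bound holds because $\mathcal G$ is Lipschitz, and it holds for each derivative of $\mathcal G$ as well. By (iii), products are bounded on the space of sums of a constant and an element of $\cN_T^{s+1/2}$. The integral remainder in Taylor's formula of order $j$ for $\mathcal G$ is therefore of order $j+1$ in that space. This gives the smoothness.
\end{proof}

\end{document}
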